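# Admissible minimax and proper Bayes minimax estimation of a normal covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider estimation of a $p\times p$ normal covariance matrix under Stein's loss. For all $n\ge p\ge2$ we give a closed-form, orthogonally equivariant, generalized Bayes minimax estimator, and we construct estimators that are both admissible and minimax. We also prove that a proper Bayes minimax estimator exists if and only if $p\ge3$.

## 1. Introduction

Let $S\sim W_p(n,\Sigma)$, with integers $n\ge p\ge 2$, and put $\Theta=\Sigma^{-1}$. Under Stein's loss the risk of an estimator $\delta$ is
$$R(\delta,\Sigma)=E_\Sigma[\operatorname{tr}(\delta\Theta)-\log\det(\delta\Theta)-p].$$
James and Stein [9] showed that the minimax risk is
$$R^*=\sum_{i=1}^p\log b_i-E_\Sigma\log\det(S\Theta),\qquad b_i=n+p+1-2i.$$

### Previous results

The triangular estimator of [9] has constant risk $R^*$ and is generalized Bayes (see [11]), but it is inadmissible. Better, orthogonally equivariant minimax estimators were found by Stein and by Dey and Srinivasan [6], by Takemura [17], and by Perron [12]. The Stein–Dey–Srinivasan estimator is itself inadmissible [13]. Bayes and Bayes-type rules for orthogonally invariant priors perform well in simulations [1, 8, 18].

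To my knowledge, no orthogonally invariant prior has been proved to give a minimax rule. Nor has an admissible minimax rule been exhibited for any $p\ge2$: complete class theory gives abstract existence, but no rule and no prior. The existence of proper Bayes minimax rules also appears to have been open. For a normal mean, such rules exist exactly in dimension at least five (Strawderman [16], Brown [3]).

### New results

Write $S=HLH'$, with $H$ orthogonal, $L=\operatorname{diag}(l_i)$ and $l_1\ge\dots\ge l_p$. Put $\nu=n-p+1$. Let $Q$ be the image of Lebesgue measure under
$$(Z,\Omega_1,\Omega_2)\mapsto\Theta=ZZ'+\Omega_1\Omega_1'+\Omega_2\Omega_2',$$
where $Z$ is $p\times\nu$ and $\Omega_1,\Omega_2$ are **skew-symmetric** $p\times p$ matrices.

Let $\mathcal C=\{x\in\mathbb R^p:x_1\ge\dots\ge x_p\}$, and let $u\in\mathcal C$ be the vector of log-eigenvalues of $\Sigma$. For a weight $w:\mathcal C\to(0,\infty)$, define a prior and its generalized Bayes rule by
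$$\pi_w(d\Theta)=w(u)(\det\Theta)^{-n/2}Q(d\Theta),\qquad \delta_w=E_{\pi_w}[\Theta\mid S]^{-1}.$$
The subscript $0$ will refer to $w\equiv1$.

**Theorem 1.** *For all $n\ge p\ge2$,*
$$\delta_0=H\operatorname{diag}(l_i/g_i)H',\qquad g_i=n-p+1+2\sum_{j\ne i}\frac{l_i}{l_i+l_j},$$
*and $R(\delta_0,\Sigma)<R^*$ for every $\Sigma$.*

Define $N_p(y)=(\sum_i b_i^2y_i^2)^{1/2}$ and $N_{p-1}(y)=\min_tN_p(y-t\mathbf 1)$. For $A\ge1$ and $d\in\{p-1,p\}$, put
$$w_d(x)=\frac{(A+x_1-x_p)^{3/2}}{N_d(x+Ae_1)^{2d-1}}\exp\Big(-\frac1A\sum_{k=1}^{p-1}\frac1{1+x_k-x_{k+1}}\Big).$$

**Theorem 2.** *For $n\ge p\ge3$ there is $A_0(n,p)$ such that the following hold for all $A\ge A_0$.*

*(a) The prior $\pi_{w_p}$ has finite mass, and its Bayes rule is admissible and minimax.*

*(b) The rule $\delta_{w_{p-1}}$ is admissible, minimax, and equivariant under orthogonal transformations and changes of scale.*

*For $n\ge p=2$, the rule $\delta_0=[(n-1)S^{-1}+2I/\operatorname{tr}S]^{-1}$ is admissible and minimax.*

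**Theorem 3.** *For $n\ge p=2$, no proper prior, invariant or not, has a minimax Bayes rule.*

Admissibility is among all estimators. I do not compute a numerical value of $A_0$. The bivariate rule has the form introduced by Efron and Morris [7].

### Method

Sheena and Takemura [14] obtained an admissible estimator of the *eigenvalues* of $\Sigma$ under a quadratic loss. They use a measure that is flat in the ordered log-eigenvalues, control the posterior uniformly as eigenvalues separate, and remove a truncation by Karlin's method [10].

Our admissibility proof resembles that scheme. Our marginal (3) is asymptotically flat, Lemma 1 gives the uniform control, and Lemma 5 is the truncation argument, in the smooth form of Blyth [2] and Brown and Hwang [4]. Minimaxity, which [14] does not consider, comes from the new prior and the inequality in Section 3. The use of weights with superharmonic square root goes back to Stein [15].

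### Notation

Put $x_i=\log l_i$, $\Delta=\min_k(x_k-x_{k+1})$, $\rho=(1+\Delta)^{-1}$, $q_{ij}=l_i/(l_i+l_j)$ and $h(t)=t-1-\log t$. Then $1\le g_i\le n+p$, and
$$b_i-g_i=2\sum_{j>i}q_{ji}-2\sum_{j<i}q_{ij}=O(e^{-\Delta}).\tag{1}$$
The positive constants $c,C$, and those implied by $O$, $\lesssim$ and $\asymp$, may depend on $n,p$ but never on $x$.

## 2. The posterior and the risk

The measure $Q$ is orthogonally invariant. For $S=L$,
$$\operatorname{tr}(S\Theta)=\sum_{i,a}l_iZ_{ia}^2+\sum_{r=1}^2\sum_{i<j}(l_i+l_j)(\Omega_r)_{ij}^2.$$
Hence
$$m_0(S):=\int e^{-\operatorname{tr}(S\Theta)/2}\,dQ\ \propto\ \prod_i l_i^{-\nu/2}\prod_{i<j}(l_i+l_j)^{-1}.\tag{2}$$
The Wishart density is proportional to $(\det\Theta)^{n/2}(\det S)^{(n-p-1)/2}e^{-\operatorname{tr}(S\Theta)/2}$. Also $dS\propto\prod_{i<j}(l_i-l_j)\,dl\,dH$, where $dH$ is Haar probability measure. After multiplying $Q$ by a constant, the marginal measure of $S$ under $\pi_0$ is therefore
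$$d\mu=\prod_{i<j}\tanh\frac{x_i-x_j}2\,dx\,dH,\qquad x\in\mathcal C.\tag{3}$$

Let $Y=L^{1/2}H'\Theta HL^{1/2}$ and $\xi=u-x$. From now on, $E$ without a subscript denotes posterior expectation under $\pi_0$. Under this posterior, $Y=GG'$, where row $i$ of $G$ is
$$\big((\zeta^0_{ia})_{a\le\nu},\ (\sqrt{q_{ik}}\,\zeta^1_{ik})_{k\le p},\ (\sqrt{q_{ik}}\,\zeta^2_{ik})_{k\le p}\big).\tag{4}$$
Here $\zeta^1,\zeta^2$ are skew-symmetric, and the free entries of $\zeta=(\zeta^0,\zeta^1,\zeta^2)$ are independent standard normal variables. Thus $EY=\operatorname{diag}(g_i)$, which gives the formula for $\delta_0$.

Define $G^\circ$ and $Y^\circ=G^\circ G^{\circ\prime}$ by replacing $q_{ik}$ with $1_{\{i<k\}}$. The rows of $G^\circ$ are independent. Row $i$ is standard normal on a coordinate subspace of dimension $b_i$ that contains all later rows.

Let $\tau_i$ be the squared distance of row $i$ from the span of the later rows, and put $\xi_i^\circ=-\log\tau_i$. Given the later rows, $\tau_i$ is $\chi^2_{n+1-i}$ and is independent of the projection of row $i$ on their span.

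**Lemma 1.** *The matrix $Y$ is almost surely positive definite. For each $s\ge1$, the $L^s$ norms of $Y,Y^\circ,\xi,\xi^\circ$ are bounded uniformly in $x\in\mathcal C$, and*
$$\|Y-Y^\circ\|_s+\|\xi-\xi^\circ\|_s\le C_s\rho^4.$$

*Proof.* The moment claims for $Y,Y^\circ,\xi^\circ$ are clear, and $|Y-Y^\circ|\lesssim e^{-\Delta/2}|\zeta|^2$.

The function $\det Y$ is a polynomial of degree $2p$ in $\zeta$. Set $\zeta^0_{p1}=1$, set $\zeta^1_{i,i+1}=1$ for odd $i$ and $\zeta^2_{i,i+1}=1$ for even $i$, and set the other free entries to zero. At this point the rows of $G$ have disjoint supports and squared lengths at least $1/2$, so $\det Y\ge2^{-p}$. Equivalence of norms on polynomials of bounded degree gives $E\det Y\ge c$.

The Carbery–Wright inequality [5] states that a nonzero polynomial $P$ of degree at most $k$ in Gaussian variables satisfies $\Pr(|P|\le tE|P|)\le Ckt^{1/k}$. So $\det Y>0$ almost surely, and $\log\det Y$ has uniformly bounded moments. The same then holds for the log-eigenvalues of $Y$. Since $H'\Sigma H=L^{1/2}Y^{-1}L^{1/2}$, the Courant–Fischer theorem gives $|\xi_i|\le\|\log Y\|_{\rm op}$. This bounds the moments of $\xi$.

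Let $I=\{p-k+1,\dots,p\}$, and put
$$D=\exp\Big(-\sum_{i\in I}\xi_i\Big),\qquad D^\circ=\exp\Big(-\sum_{i\in I}\xi^\circ_i\Big)=\det Y^\circ_{II}.$$
The product of the $k$ largest eigenvalues of $H'\Theta H$ lies between its principal minor indexed by $I$ and the sum of all its principal $k$-minors. Hence
$$0\le D-\det Y_{II}\lesssim e^{-\Delta}|\zeta|^{2k},\qquad |D-D^\circ|\lesssim e^{-\Delta/2}|\zeta|^{2k}.$$
On the event $\min(D,D^\circ)\ge e^{-\Delta/4}$ we get $|\log D-\log D^\circ|\lesssim e^{-\Delta/4}|\zeta|^{2k}$. By Markov's inequality for the logarithms, the complement has probability $O(\rho^N)$ for every $N$. Cauchy–Schwarz now gives $\|\log D-\log D^\circ\|_s\le C_s\rho^4$. Taking differences in $k$ finishes the proof. ∎

Call a positive function $w$ on $\mathcal C$ *moderate* if $w(x')\le Cw(x)(1+|x'-x|)^N$ for all $x,x'\in\mathcal C$. Lipschitz functions bounded away from zero are moderate. So are sums, products and real powers of moderate functions. Our estimates may depend on these constants $C,N$, which will be uniform over each family of weights we use.

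For moderate $w$, put
$$W(x)=Ew(x+\xi),\qquad E_w[\,\cdot\,]=E[\,\cdot\;w(x+\xi)]/W(x),\qquad g_i^w=E_wY_{ii}.$$
The marginal of $S$ under $\pi_w$ is $W\,d\mu$. Lemma 1 shows that all $E_w$-moments of $Y$ and $\xi$ are bounded, and that
$$W\asymp w,\qquad g_i^w\asymp1.\tag{5}$$
For the lower bounds, apply $(EX)^2\le E[X(1+|\xi|)^{-N}]\,E[X(1+|\xi|)^N]$ with $X=1$ and $X=Y_{ii}$.

Conjugating $Y$ by a diagonal sign matrix preserves its law and leaves $\xi$ unchanged. So $E_wY$ is diagonal and $\delta_w=H\operatorname{diag}(l_i/g_i^w)H'$.

The next lemma is a form of the Stein–Haff identity.

**Lemma 2.** *For moderate $w$, we have $R(\delta_w,\Sigma)-R^*=E_\Sigma U_w$, where*
$$U_w=(n-p-1)\sum_i\frac1{g_i^w}+\sum_{i,j}\frac{\operatorname{Var}_w(Y_{ij})}{g_i^wg_j^w}+\sum_i\log\frac{g_i^w}{b_i}-p.\tag{6}$$

*Proof.* Write $\delta=\delta_w$ and $M=\delta^{-1}$. The derivative of $\delta$ in a symmetric direction $K$ is
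$$\tfrac12E_w\big[\delta(\Theta-M)\delta\,\operatorname{tr}((\Theta-M)K)\big].$$
Taking the trace of this linear map of $K$ gives $2\operatorname{div}\delta=E_w\operatorname{tr}[(\delta(\Theta-M))^2]$, which is the double sum in (6). Integration by parts against the Wishart density gives
$$E_\Sigma\operatorname{tr}(\Theta\delta)=E_\Sigma[(n-p-1)\operatorname{tr}(S^{-1}\delta)+2\operatorname{div}\delta].$$

To justify this, insert $\phi(\epsilon(\operatorname{tr}S+\operatorname{tr}S^{-1}))$, with $\phi$ smooth, compactly supported and equal to $1$ near $0$. Since $\delta\le CS$, the derivative of this cutoff along $\delta$ is uniformly bounded and tends to zero pointwise as $\epsilon\to0$. The divergence of $\delta$ is bounded, so dominated convergence applies.

Finally, $-\log\det(\delta\Theta)=\sum\log g_i^w-\log\det(S\Theta)$. ∎

## 3. Proof of Theorem 1

We prove that
$$ce^{-\Delta}\le-U_0\le Ce^{-\Delta}.\tag{7}$$
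By continuity we may assume that the $l_i$ are distinct. Put
$$g(t)=n-p+2\sum_k\frac t{t+l_k},\qquad f=1/g,\qquad f_i=f(l_i)=1/g_i,\qquad \sigma_i=\sum_{k\ne i}q_{ik}q_{ki}.$$

### Step 1: a formula for $U_0$

By (4), $\operatorname{Var}Y_{ii}=2g_i-4\sigma_i$. For $i<j$,
$$\operatorname{Var}Y_{ij}=\nu+2\sum_{k\ne i,j}q_{ik}q_{jk}=g_j-2\sum_{k=1}^pq_{jk}q_{ki}.$$
Substitution in (6) gives
$$U_0=\sum_ih(b_i/g_i)-4\sum_i\sigma_if_i^2-P,\tag{8}$$
where
$$P=4\sum_{i<j}\sum_kq_{jk}q_{ki}f_if_j=2\sum_{i<j}l_j\frac{f_j-f_i}{l_i-l_j}.$$
Each product $q_{jk}q_{ki}$ here is at most $e^{-\Delta}$, and the two with $k=i,j$ sum to $q_{ji}$. Thus $P\asymp e^{-\Delta}$. Since $\sigma_i\lesssim e^{-\Delta}$ and $h\ge0$, the upper bound in (7) follows.

### Step 2: an integral identity

Let $\varepsilon_a(t)=t/(t+a)-1_{\{t>a\}}$. For $b\ge1$, let
$$\kappa(b)=-\tfrac12\int_0^1\log(1-s^2/b^2)\,ds.$$
Expanding the logarithm shows that $\kappa$ is positive and convex. Also $\kappa(1)=1-\log2$. We claim that
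$$\int_0^\infty\Big(\sum_i\varepsilon_{l_i}\Big)^2(-f')\,dt=\sum_i\big[h(b_i/g_i)+\kappa(b_i)\big].\tag{9}$$

Put $\beta(t)=n-p+2\#\{k:l_k<t\}$, which jumps from $b_i-1$ to $b_i+1$ at $l_i$. The left side of (9) is $\frac14\int(1-\beta/g)^2g'\,dt$.

Let $\Psi(\beta,g)=\int_\beta^g(1-\beta/s)^2ds$. Then $\partial_\beta\Psi=-2h(\beta/g)$, and $\Psi(\beta(t),g(t))\to0$ as $t\to0$ or $t\to\infty$. Integrating between the jumps gives
$$\tfrac14\sum_i[\Psi(b_i-1,g_i)-\Psi(b_i+1,g_i)]=\tfrac12\sum_i\int_{b_i-1}^{b_i+1}h(\beta/g_i)\,d\beta.$$
This equals the right side of (9). The derivation is valid with any nonnegative real number in place of $n-p$.

### Step 3: the off-diagonal terms of (9)

The rational function $g$ increases between its poles, and $g(0)\ge0$. It therefore has $p$ simple zeros $-z_r\le0$, and
$$f(t)=f(\infty)+\sum_r\frac{c_r}{t+z_r},\qquad c_r>0.\tag{10}$$

**Lemma 3.** *For $0<a\le b$ and $z\ge0$,*
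$$\int_0^\infty\frac{\varepsilon_a(t)\varepsilon_b(t)}{(t+z)^2}\,dt\le\frac{a\log2}{(a+z)(b+z)}.$$
*If $a=b$, then $\log2$ can be replaced by $2\kappa(1)$.*

*Proof.* Discard the interval $(a,b)$, where the integrand is negative. Map $(b,\infty)$ onto $(0,a)$ by $t\mapsto ab/t$. After multiplication by $(a+z)(b+z)$, what remains is
$$\int_0^a\frac{\psi(\theta_1)+\psi(\theta_2)}{(t+a)(t+b)}\,dt,$$
where
$$\psi(\theta)=(t+\theta(a-t))(t+\theta(b-t)),\qquad\theta_1=\frac t{t+z},\qquad\theta_2=\frac{tz}{ab+tz}.$$
The function $\psi$ is convex and increasing on $[0,1]$. Also $\theta_1+\theta_2\le1$, because $t^2\le ab$. So the numerator is at most $\psi(0)+\psi(1)=t^2+ab\le a(t+b)$, and the integral is at most $a\log2$. For $a=b$, use $\int_0^a(t^2+a^2)(t+a)^{-2}dt=2a(1-\log2)$. ∎

By (10) and Lemma 3,
$$2\sum_{i<j}\int_0^\infty\varepsilon_{l_i}\varepsilon_{l_j}(-f')\,dt\le P\log2.\tag{11}$$

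### Step 4: the diagonal terms of (9)

Let $\tilde\kappa$ equal $\kappa$ on $\{1\}\cup[2,\infty)$ and be linear on $[1,2]$. It is convex. We claim that
$$J_i:=\int_0^\infty\varepsilon_{l_i}^2(-f')\,dt\le\tilde\kappa(g_i)+4\sigma_if_i^2.\tag{12}$$

*Case $g_i<2$.* Since $g_i\ge\nu+p-i$, we must have $\nu=1$ and $i=p$. Then $4\sigma_i\ge2\sum_{k\ne i}q_{ik}=g_i-1$. Lemma 3 gives
$$J_i\le-2\kappa(1)l_if'(l_i)=\kappa(1)(1+4\sigma_i)f_i^2.$$
As $\kappa(1)<1/2$,
$$J_i-4\sigma_if_i^2\le\kappa(1)(1-4\sigma_i)f_i^2\le\kappa(1)(2-g_i)\le\tilde\kappa(g_i).$$

*Case $g_i\ge2$.* Write $t=sl_i$, and put $g_*=g_i-1+2s/(1+s)$ and $f_*=1/g_*$. Identity (9) for a single eigenvalue gives $\int\varepsilon_{l_i}^2(-df_*)=\kappa(g_i)$. The function $\varepsilon_{l_i}^2$ is continuous, is $O(t^2)$ at zero, and vanishes at infinity. Integration by parts therefore gives
$$J_i-\kappa(g_i)=\int_0^1(f-f_*)\frac{2s\,ds}{(1+s)^3}+\int_1^\infty(f_*-f)\frac{2\,ds}{(1+s)^3}.$$

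For $s>1$, concavity gives $0\le g-g_*\le2\sigma_i(s-1)$, and $g,g_*\ge g_i$. The second integral is thus at most $\sigma_if_i^2$.

For $s<1$, write $g_*=\sum\alpha_k$ and $g=\sum\alpha_k'$, where
$$\alpha_i=\alpha_i'=n-p+\frac{2s}{1+s},\qquad \alpha_k=2q_{ik},\quad\alpha_k'=\frac{2t}{t+l_k}\quad(k\ne i).$$
For $k\neq i$ we have $\alpha_k/\alpha_k'=1+q_{ki}(1/s-1)$. Cauchy–Schwarz gives
$$g_*^2/g\le\sum_k\alpha_k^2/\alpha_k'=g_*+2\sigma_i(1/s-1).$$
Hence $f-f_*\le2\sigma_i(1/s-1)f_*^2$. Since $g_i\ge2$, we also have $g_*\ge g_i(1+3s)/(2(1+s))$. The first integral is thus at most
$$16\sigma_if_i^2\int_0^1\frac{1-s}{(1+3s)^2}\,ds=\tfrac{16}9(3-\log4)\,\sigma_if_i^2\le3\sigma_if_i^2.$$
This proves (12).

### Step 5: conclusion

Choose subgradients $k_i$ of $\tilde\kappa$ at $g_i$. They satisfy $k_1\ge\dots\ge k_p$. The $b_i$ are integers, so $\tilde\kappa(b_i)=\kappa(b_i)$. By (1),
$$\sum_i[\kappa(b_i)-\tilde\kappa(g_i)]\ge\sum_ik_i(b_i-g_i)=2\sum_{i<j}q_{ji}(k_i-k_j)\ge0.$$
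Combining this with (8), (9), (11) and (12) gives
$$U_0\le-(1-\log2)P.$$
This proves (7), and Theorem 1 follows from Lemma 2. ∎

## 4. Weights that preserve minimaxity

Let $\mathcal L=\sum_ib_i^{-2}\partial_i^2$. For a smooth weight $w$, write $a=\nabla w/w$ and $B=\nabla^2w/w$, both evaluated at $x$.

**Lemma 4.** *Let $w$ and $\omega$ be moderate.*

*(i) If $|\nabla^2w|\le\omega w$ and $|a|+\omega\lesssim1$ on $\mathcal C$, then*
$$W/w=1+O(|a|+\omega),\qquad g_i^w-g_i=-2a_i+O(\omega+|a|^2+|a|\rho^4).$$

*(ii) If $|\nabla^3w|\le\omega w$ and $|a|+|B|+\omega\le\eta$ on $\mathcal C$, with $\eta$ sufficiently small, then*
$$U_w=U_0+8\frac{\mathcal L\sqrt w}{\sqrt w}+O\big(\omega+\eta\rho^4+\eta(|a|^2+|B|)\big).$$

*Proof.* Multiplying row $i$ of $G^\circ$ by $e^{-t/2}$ changes $\xi^\circ$ to $\xi^\circ+te_i$. So for any polynomial $K$,
$$k_i(t):=EK(\xi^\circ+te_i)=E\big[K(\xi^\circ)\,e^{b_it/2-(e^t-1)Y^\circ_{ii}/2}\big].\tag{13}$$
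In particular, $\operatorname{Cov}(Y_{ii}^\circ,a\cdot\xi^\circ)=-2a_i$.

(i) Since $\mathcal C$ is convex, Taylor's theorem gives
$$w(x+\xi)/w(x)=1+a\cdot\xi+O\big(\omega(x)(1+|\xi|)^N\big).$$
Now use $g_i^w-g_i=\operatorname{Cov}(Y_{ii},w(x+\xi))/W$, together with Lemma 1 and (5).

(ii) Put $K(\xi)=1+a\cdot\xi+\frac12\xi'B\xi$. Then $w(x+\xi)/w(x)=K(\xi)+O(\omega(x)(1+|\xi|)^N)$.

Let $X$ be the vector of all $Y_{ii}$ and all $Y_{ij}^2$, and let $X^\circ$ be its analogue for $Y^\circ$. Formula (6) has the form $U_w=\Phi(E_wX)$, where $\Phi$ is smooth wherever the $g_i^w$ are positive. Put
$$v=\operatorname{Cov}(X^\circ,K(\xi^\circ))/EK(\xi^\circ)=O(\eta).$$
The constant term of $K$ does not contribute to covariances. Lemma 1 therefore gives
$$E_wX=EX+v+O(\omega+\eta\rho^4),\qquad EX=EX^\circ+O(\rho^4).$$
The first two derivatives of $\Phi$ are bounded near these points, so
$$U_w-U_0=\Phi(EX^\circ+v)-\Phi(EX^\circ)+O(\omega+\eta\rho^4).\tag{14}$$

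The vector $EX^\circ+v$ equals $E_KX^\circ$, where $E_K[\,\cdot\,]=E[\,\cdot\;K(\xi^\circ)]/EK(\xi^\circ)$. Positivity of $K$ is not needed. Put $\gamma_i=E_KY_{ii}^\circ$ and $V_i=E_K(Y_{ii}^\circ)^2-\gamma_i^2$.

Let $i<j$. Conditionally on all the $\tau_k$ and on the rows after row $i$, the variable $Y^\circ_{ij}$ is $N(0,Y_{jj}^\circ)$. Hence $E_K(Y_{ij}^\circ)^2=\gamma_j$, and
$$\Phi(E_KX^\circ)=\sum_i\Big[h(b_i/\gamma_i)+\frac{V_i-2\gamma_i}{\gamma_i^2}\Big].$$
Differentiating (13) gives
$$\gamma_i=b_i-2(\log k_i)'(0),\qquad V_i-2\gamma_i=4(\log k_i)''(0).$$
Taking $K=1$ shows that $\Phi(EX^\circ)=0$. For our $K$, we have $k_i(0)=1+O(\eta)$, $k_i'(0)=a_i+O(|B|)$ and $k_i''(0)=B_{ii}$. Thus
$$\Phi(E_KX^\circ)=\sum_i\frac{4B_{ii}-2a_i^2}{b_i^2}+O\big(\eta(|a|^2+|B|)\big).$$
The sum equals $8\mathcal L\sqrt w/\sqrt w$. Substituting in (14) proves (ii). ∎

**Minimaxity in Theorem 2.** Let $p\ge3$ and $w=w_d$. Put
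$$\eta=1/A,\qquad y=x+Ae_1,\qquad\lambda=y_1-y_p,\qquad r=N_d(y).$$
Then $\lambda\le\sqrt2\,r$ and $\lambda^{-1}\le\min(\eta,\rho)$. The functions $\lambda,r,\rho,w$ are moderate uniformly in $A$, and no constant in this argument depends on $A$.

Write $w=V^2e^F$, where $V=\lambda^{3/4}r^{-(d-1/2)}$ and $F=-\eta\sum_k(1+x_k-x_{k+1})^{-1}$.

In the coordinates $b_iy_i$, the operator $\mathcal L$ is the Laplacian. The function $r$ is the length of the projection on a $d$-dimensional subspace, and $\lambda$ is a linear function of that projection. Hence
$$\frac{\mathcal L(\lambda^\beta r^{-\gamma})}{\lambda^\beta r^{-\gamma}}=\beta(\beta-1)\frac{b_1^{-2}+b_p^{-2}}{\lambda^2}+\frac{\gamma(\gamma+2-d-2\beta)}{r^2}.$$
For $\beta=3/4$ and $\gamma=d-1/2$ the last term vanishes. So $\mathcal LV/V\le-c\lambda^{-2}$.

Direct differentiation gives $\mathcal LF\le-c\eta\rho^3$ and, for $k=1,2,3$,
$$|\nabla^k\log V|\lesssim\lambda^{-k},\qquad|\nabla^kF|\lesssim\eta\rho^{k+1}.$$
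Put $\Gamma=\lambda^{-2}+\eta\rho^3$. Since $\eta\rho^2/\lambda\le\sqrt\eta\,\Gamma$,
$$\frac{\mathcal L\sqrt w}{\sqrt w}=\frac{\mathcal LV}V+\frac{\mathcal LF}2+O\Big(\frac{\eta\rho^2}\lambda+\eta^2\rho^4\Big)\le-(c-C\sqrt\eta)\,\Gamma.$$

The derivative bounds also give
$$|a|+|B|\lesssim\eta,\qquad |a|^2+|B|\lesssim\Gamma,\qquad|\nabla^3w|/w\lesssim\lambda^{-3}+\eta\rho^4.$$
The last bound is a moderate function, and $\lambda^{-3}\le\eta\Gamma$. For small $\eta$, Lemma 4(ii) and (7) now yield
$$U_w\le-ce^{-\Delta}-c\eta\rho^3+C\eta\rho^4.$$
Choose $\Delta_0$, independent of $\eta$, such that $C\rho\le c$ when $\Delta\ge\Delta_0$. Then take $\eta$ so small that $C\eta<ce^{-\Delta_0}$. It follows that $U_w<0$ everywhere, so $R(\delta_w,\Sigma)<R^*$ for all $\Sigma$. ∎

## 5. Admissibility and finite mass

**Lemma 5.** *Suppose that $w$ is moderate, that $\delta_w$ has bounded risk, and that*
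$$\int_{\mathcal C\cap\{|x|\le t\}}w\,dx\le Ct^2\qquad(t\ge1).\tag{15}$$
*Then $\delta_w$ is admissible.*

*Proof.* For $0<\epsilon\le1/2$ and $T\ge1$, put
$$\chi=(1+|x|^2)^{-\epsilon}(1+|x|^2/T^2)^{-2},\qquad\omega=\frac\epsilon{1+|x|}+\frac1{T+|x|}.$$
These functions are moderate uniformly in $\epsilon$ and $T$, and $|\nabla\chi|\lesssim\omega\chi$. By (3), (5) and (15), the prior $\pi_{w\chi}$ has finite mass. The mean value theorem and Lemma 1 give
$$g_i^{w\chi}-g_i^w=\frac{\operatorname{Cov}_w(Y_{ii},\chi(x+\xi))}{E_w\chi(x+\xi)}=O(\omega).$$

Under $\pi_{w\chi}$, the posterior expected loss of $\delta_w$ exceeds the minimum by $\sum_ih(g_i^{w\chi}/g_i^w)=O(\omega^2)$. So the excess Bayes risk of $\delta_w$ is
$$\lesssim\int_{\mathcal C}w\chi\omega^2\,dx\lesssim\epsilon+T^{-2\epsilon}.$$
The last step sums (15) over dyadic shells. Take $T=e^{1/\epsilon^2}$ and let $\epsilon\to0$. The excess tends to zero, and $\chi\to1$ pointwise.

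Suppose that $\delta'$ dominates $\delta_w$. By convexity of the loss we may take $\delta'$ nonrandomized. The loss is strictly convex and the Wishart laws are mutually equivalent, so $\delta''=(\delta'+\delta_w)/2$ has strictly smaller risk than $\delta_w$ at every $\Sigma$. But
$$\int[R(\delta_w,\Sigma)-R(\delta'',\Sigma)]\,\chi(u)\,d\pi_w$$
is at most the excess Bayes risk, which tends to zero. This contradicts Fatou's lemma. ∎

**Completion of the proof of Theorem 2.** Fix $A\ge A_0$. On $\mathcal C$, the function $r$ is bounded below and $w_d\lesssim r^{5/2-2d}$.

If $d=p\ge3$, then $2d-5/2>d$, so $w_p$ is integrable. By (3) and (5), $\pi_{w_p}$ has finite mass $\int W\,d\mu$.

If $d=p-1\ge2$, integrate separately along $\mathbf 1$ and across it. The left side of (15) is at most a constant times
$$t\int_c^{Ct}r^{3/2-d}\,dr\lesssim t^{3/2}.$$
In this case $w_d$ and the posterior law of $(Y,\xi)$ depend only on the differences of the $x_i$. This gives scale equivariance.

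If $p=2$ and $w\equiv1$, condition (15) is immediate.

Lemma 5 applies in all three cases. ∎

## 6. Proof of Theorem 3

Let $p=2$. Suppose that a proper prior $\pi$ has a minimax Bayes rule $\delta$. Then almost everywhere $\delta=M^{-1}$, where
$$M=-2\nabla\log m,\qquad m(S)=\int(\det\Theta)^{n/2}e^{-\operatorname{tr}(S\Theta)/2}\,d\pi.$$
The function $m$ is finite, smooth and log-convex on the positive definite cone. We show that minimaxity makes the marginal density decay too slowly to be integrable.

### Step 1: a uniform bound

We claim that $M(S)\le CS^{-1}$. A linear change of coordinates preserves the hypotheses, so it suffices to bound $M(I)$ by a constant depending only on $n$.

Since $R(\delta,I)\le R^*$, the set $\{I/4\le S\le I/2\}$ contains a point $S_1$ at which the loss is at most $C$. Hence $M(S_1)\le CI$. Convexity of $\log m$ gives
$$\operatorname{tr}[M(I)(I-S_1)]\le\operatorname{tr}[M(S_1)(I-S_1)].$$
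As $I-S_1\ge I/2$, the claim follows.

For $x\in\mathbb R^2$ and $S=H\operatorname{diag}(e^{x_i})H'$, define
$$F(x,H)=\log\frac{m(S)}{m_0(S)},\qquad D=\operatorname{diag}(g_i/l_i)^{1/2}\,H'\delta H\,\operatorname{diag}(g_i/l_i)^{1/2}.$$
Put $z_i=D_{ii}-1$ and $\Lambda=\operatorname{tr}D-\log\det D-2$. Hadamard's inequality gives $\Lambda\ge\sum_ih(1+z_i)$.

We have $\partial_iF=\frac12g_i(1-(D^{-1})_{ii})$. By the claim, $D\ge cI$, so $\nabla_xF$ is bounded. The bound $D\ge cI$ also gives $0\le D+D^{-1}-2I\le C\Lambda I$. Therefore
$$\partial_iF=\tfrac12g_iz_i+O(\Lambda).\tag{16}$$

Since $\pi$ is proper, $\int e^Fd\mu<\infty$. As $F$ is Lipschitz in $x$, a translation shows that for every fixed $A$,
$$\iint_{x_1-x_2>-A}e^F\,dx\,dH<\infty.\tag{17}$$

### Step 2: test priors

Let $y=x+Ae_1$, $\lambda=y_1-y_2$ and $r=N_2(y)$, with $A\ge2$. For $T\ge1$, put
$$\chi=(1+r^2/T^2)^{-2},\qquad w=\chi\lambda^2/r^2.$$
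The weight $w$ is integrable on $\mathcal C$ and moderate uniformly in $A$ and $T$. It satisfies $|\nabla^kw|\lesssim\lambda^{-k}w$ for $k=1,2$. No constant below depends on $T$.

Put $\theta_i=1-g_i^w/g_i$. Under $\pi_w$, the posterior expected loss of $\delta$ minus that of $\delta_0$ is $\Lambda-\theta\cdot z$. Minimaxity of $\delta$, Lemma 2 and (7) give
$$\int(\Lambda-\theta\cdot z)\,W\,d\mu\le\int(-U_0)\,W\,d\mu\lesssim\int_{\mathcal C}e^{-\Delta}\frac{\lambda^2}{r^2}\,dx<\infty.\tag{18}$$

Let $\theta_i'=\theta_i-4(w/W)g_iy_i/r^2$. By Lemma 4(i), $|\theta'|\lesssim1/\lambda$ uniformly in $A$. We use (16), the bound $\Lambda\ge\sum h(1+z_i)$, and the identity
$$\sup_{z>-1}[tz-h(1+z)]=-t-\log(1-t)=t^2/2+O(|t|^3)\qquad(|t|\le1/2).$$
For sufficiently large $A$, these give on $\mathcal C$
$$\Lambda-\theta\cdot z+8\frac wW\frac{y\cdot\nabla F}{r^2}\ \ge\ \Big(1-\frac Cr\Big)\Lambda-\theta'\cdot z\ \ge\ -\frac{|\theta'|^2}2-\frac C{\lambda^3}.\tag{19}$$

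Fix such an $A$. Constants may now depend on it. Lemma 4(i) and (1) give $W/w=1+O(1/\lambda)$ and
$$\theta_i'=s_i+O\Big(\frac1{\lambda^2}+\frac1{T+r}\Big),\qquad s_i=\frac2{b_i}\,\partial_i\log\frac{\lambda^2}{r^4}.$$
The resulting errors in (19) are integrable uniformly in $T$, because
$$\int_{\mathcal C}w\Big(\frac1{\lambda^3}+\frac1{\lambda(T+r)}\Big)dx\lesssim\int_{\mathcal C}\frac{dx}{\lambda r^2}+\frac1T\int_{\mathbb R^2}\frac\chi r\,dx\le C.$$
Integrating (19) against $W\,d\mu$ and using (18), we obtain
$$8\int w\,\frac{y\cdot\nabla F}{r^2}\,d\mu\ \ge\ -\frac12\int_{\mathcal C}w|s|^2dx-C.\tag{20}$$

### Step 3: the contradiction

In (20), replace $\mathcal C$ by the larger set $\{\lambda>0,\ r\ge1\}$, and drop the factor $\tanh(\Delta/2)$ from $d\mu$. The right side can only decrease. The left side changes by $O(1)$. Indeed, its integrand is $O(\lambda^2/r^3)$, which is integrable on $\{0<\lambda<A,\ r\ge1\}$ and is integrable against $e^{-\Delta}$ on $\mathcal C$.

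Use polar coordinates for $(b_1y_1,b_2y_2)$, with $r=e^t$ and $\lambda=kr\sin\varphi$, where $k^2=b_1^{-2}+b_2^{-2}$. Then
$$w=k^2\chi\sin^2\varphi,\qquad|s|^2=\frac{16}{r^2\sin^2\varphi},\qquad y\cdot\nabla F=\partial_tF,\qquad dx=\frac{r^2\,dt\,d\varphi}{b_1b_2}.$$
Define
$$J(t)=2t+\frac2\pi\int\!\!\int_0^\pi F\sin^2\varphi\,d\varphi\,dH.$$
Regarding $\chi$ as a function of $t$, inequality (20) becomes $\int_0^\infty\chi J'\,dt\ge-C$. Since $|J(t)|\lesssim e^t$, we may integrate by parts and get
$$\int_0^\infty J\,(-\chi')\,dt\ge-C\qquad\text{for all }T\ge1.\tag{21}$$

On the other hand, Jensen's inequality and (17) give $\int_0^\infty e^J\,dt<\infty$. The functions $-\chi'$ are nonnegative and uniformly bounded. As $T\to\infty$, they tend to zero pointwise, while their integrals over $(0,\infty)$ tend to one. Dominated convergence gives $\int_0^\infty e^J(-\chi')\,dt\to0$. A second application of Jensen's inequality gives $\int_0^\infty J(-\chi')\,dt\to-\infty$. This contradicts (21). ∎

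## References

1. J. O. Berger, D. Sun and C. Song, Bayesian analysis of the covariance matrix of a multivariate normal distribution with a new class of priors, *Ann. Statist.* 48 (2020).
2. C. R. Blyth, On minimax statistical decision procedures and their admissibility, *Ann. Math. Statist.* 22 (1951).
3. L. D. Brown, Admissible estimators, recurrent diffusions, and insoluble boundary value problems, *Ann. Math. Statist.* 42 (1971).
4. L. D. Brown and J. T. Hwang, A unified admissibility proof, in *Statistical Decision Theory and Related Topics III* (1982).
5. A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, *Math. Res. Lett.* 8 (2001).
6. D. K. Dey and C. Srinivasan, Estimation of a covariance matrix under Stein's loss, *Ann. Statist.* 13 (1985).
7. B. Efron and C. Morris, Multivariate empirical Bayes and estimation of covariance matrices, *Ann. Statist.* 4 (1976).
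8. L. R. Haff, The variational form of certain Bayes estimators, *Ann. Statist.* 19 (1991).
9. W. James and C. Stein, Estimation with quadratic loss, *Proc. Fourth Berkeley Symp.* 1 (1961).
10. S. Karlin, Admissibility for estimation with quadratic loss, *Ann. Math. Statist.* 29 (1958).
11. Y. Maruyama and W. E. Strawderman, A Gaussian sequence approach for proving minimaxity: a review, arXiv:1810.02088.
12. F. Perron, Minimax estimators of a covariance matrix, *J. Multivariate Anal.* 43 (1992).
13. Y. Sheena and A. Takemura, Inadmissibility of non-order-preserving orthogonally invariant estimators of the covariance matrix in the case of Stein's loss, *J. Multivariate Anal.* 41 (1992).
14. Y. Sheena and A. Takemura, Admissible estimator of the eigenvalues of variance-covariance matrix for multivariate normal distributions: detailed proof, arXiv:0908.1701.
15. C. Stein, Estimation of the mean of a multivariate normal distribution, *Ann. Statist.* 9 (1981).
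16. W. E. Strawderman, Proper Bayes minimax estimators of the multivariate normal mean, *Ann. Math. Statist.* 42 (1971).
17. A. Takemura, An orthogonally invariant minimax estimator of the covariance matrix of a multivariate normal population, *Tsukuba J. Math.* 8 (1984).
18. R. Yang and J. O. Berger, Estimation of a covariance matrix using the reference prior, *Ann. Statist.* 22 (1994).
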